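# Unique ergodicity on compact Kähler surfaces with arbitrary singularities and no transverse regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Riemann surface lamination in a compact Kähler surface, singular along any closed pluripolar set, directs at most one ray of positive harmonic currents modulo closed ones. Nothing is assumed about the singularities or about transverse regularity. In particular, every holomorphic foliation of such a surface with no directed positive closed current is uniquely ergodic. We also prove that diffuse foliated cycles of nonsingular laminations have self-intersection zero. Hence there are none in $\mathbb P^2$, which answers a question in Dujardin's survey [Du].

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler surface. A *harmonic current* is a positive $(1,1)$-current $T$ with $\partial\bar\partial T=0$. Its trace measure is $\|T\|=T\wedge\omega$, its mass is $\int T\wedge\omega$, and $\{T\}\in H^{1,1}(X,\mathbb R)$ is its class.

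Let $E\subset X$ be closed and pluripolar, so that $E\subset\{\psi=-\infty\}$ for a quasi-plurisubharmonic function $\psi$. By [GZ], this is equivalent to $E$ being locally pluripolar.

A *lamination with singular set $E$* is a closed subset $Y$ of $X\setminus E$ covered by flow boxes. A flow box is an open subset $U\subset X\setminus E$ of a coordinate bidisc such that $Y\cap U$ is a disjoint union of holomorphic graphs, the plaques
$$\Gamma_a=\{w=g_a(z),\ |z|<1\},\qquad g_a(0)=a,\quad |g_a|<1/10 .$$
Plaques through the same point must agree near that point. No regularity in $a$ is required.

A harmonic current on $X$ is *directed* if it is supported in $Y\cup E$ and, in flow boxes,
$$T=\int h_a[\Gamma_a]\,d\mu(a),$$
with $h_a$ positive harmonic and $\mu$ a positive measure. After shrinking the box, we may assume that $h_a(0)=1$ and that $\mu$ is finite. We call $T$ *diffuse* if these measures $\mu$ have no atoms. Let $\mathcal H$ be the cone of directed harmonic currents, and $\mathcal C$ the subcone of closed ones.

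### Previous results

Fornæss and Sibony [FS1] considered singular laminations in $\mathbb P^2$ with $\mathcal C=\{0\}$ and a small singular set. They proved that there is a unique current of mass one *minimizing energy*. For nonsingular $C^1$ or Lipschitz laminations they proved uniqueness outright.

Uniqueness was later proved for holomorphic foliations with hyperbolic singularities, in $\mathbb P^2$ [FS2, DS] and in homogeneous surfaces [PG]. Deroin and Kleptsyn [DK] treated minimal sets of nonsingular transversely conformal foliations. The best result I know in the present setting is the following.

> **Theorem (Dinh–Nguyên–Sibony [DNS2]).** For a holomorphic foliation of $X$ with only *hyperbolic* singularities, or a nonsingular *bi-Lipschitz* lamination in $X$, if $\mathcal C=\{0\}$ then $\mathcal H$ has a unique element of mass one.

For a diffuse closed current $Z$ on a nonsingular lamination, $\{Z\}^2=0$ was known under Lipschitz regularity or a finite energy hypothesis [HM, FS1, Ka]. Dujardin [Du, Question 1.4] lists as open whether $\mathbb P^2$ carries such a current when neither is assumed.

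### New results

Call a set *polar* if it lies in $\{v=-\infty\}$ for a quasi-subharmonic function $v$, meaning $\Delta v\ge -C$. Pluripolar sets are polar.

**Theorem A.** *For any lamination in $X$ with closed pluripolar singular set, one of the following holds.*

1. *Every directed harmonic current is closed.*
2. *There is a non-closed $T_0\in\mathcal H$ of mass one such that $\mathcal H=\mathbb R_{\ge0}T_0+\mathcal C$. It is the only element of $\mathcal H$ of mass one that charges no polar set, and $\{T_0\}^2>0$.*

*In particular, if $\mathcal C=\{0\}$, there is at most one directed harmonic current of mass one.*

Thus the energy minimizer of [FS1] is in fact the only directed harmonic current of mass one.

**Corollary B.** *Let $\mathcal F$ be a holomorphic foliation of $X$, with arbitrary singularities, that directs no nonzero positive closed current. Then it directs exactly one harmonic current $T$ of mass one. For the universal covering $\phi:\mathbb D\to L$ of any leaf, the currents $\phi_*(\log^+(r/|\zeta|))$, normalized to mass one, converge to $T$ as $r\to1$.*

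This covers saddle-nodes, real eigenvalue ratios, nonlinearizable points and degenerate points.

**Theorem C.** *Suppose $E=\emptyset$, and let $Z\in\mathcal C$ be diffuse. Then $\{Z\}\cdot\{T\}=0$ for all $T\in\mathcal H$. In particular $\{Z\}^2=0$, and if $Z\neq0$ then $\mathcal H=\mathcal C$.*

**Corollary D.** *No nonsingular compact lamination in $\mathbb P^2$ directs a nonzero diffuse positive closed current. Every nonempty such lamination without compact leaves directs exactly one harmonic current of mass one.*

### Method

The proofs in [FS1, FS2, DNS2] show that the self-intersection $Q(T)$ of a directed current vanishes. This requires precise control at the singular points. We neither prove nor use this vanishing for non-closed currents. Instead we prove that $Q(T_1-T_2)\ge0$: whatever the singularities contribute, it has the favourable sign.

The form $Q$, its use with the Hodge index theorem, and the final step of §5 come from [FS1]. The truncation in §3 is modelled on Bedford and Taylor's non-pluripolar product. The sign is an analogue of the Cauchy–Schwarz inequalities of Teissier for mixed multiplicities and of Cegrell for mixed Monge–Ampère masses. Section 6 adapts Kiselman's attenuation of singularities and Richberg's gluing.

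## 2. Potentials and heat flow

Put $dV=\omega^2/2$, and define $\Lambda$ on $(1,1)$-forms by $\beta\wedge\omega=(\Lambda\beta)\,dV$. Then $\Delta=2\Lambda i\partial\bar\partial$ is the Laplace–Beltrami operator. Functions are integrated against $dV$ unless stated otherwise.

Let $P_t$ be the heat semigroup of the Hodge Laplacian, and write $T_t=P_tT$. Since $X$ is Kähler, $P_t$ commutes with $\partial$, $\bar\partial$ and $\Lambda$. If $\Delta v\ge-C$, then $v_t+Ct$ decreases, as $t\downarrow0$, to the upper semicontinuous representative of $v$. We always use this representative.

Let $d(x,y)$ be the Riemannian distance and put $k_t(x,y)=t^{-2}e^{-d(x,y)^2/4t}$. We use two standard facts.

* A harmonic current satisfies $\|T\|(B(x,r))\le Cr^2$ [Sk].
* For $0<t\le1$, the heat kernel on $(1,1)$-forms is
$$k_t(x,y)\big(\kappa(x,y)\Pi_{xy}+O(t)\big)+O(t).$$
Here $\kappa\ge0$ is smooth and supported near the diagonal, and $\Pi_{xy}$ is parallel transport along the shortest geodesic [BGV, Ch. 2].

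Write $T=\tau\|T\|$, with $\tau(y)$ a positive $(1,1)$-form of trace one. Put
$$G_t(x)=\int k_t(x,y)\,d\|T\|(y),\qquad T^0_t(x)=\int k_t(x,y)\kappa(x,y)\,\Pi_{xy}\tau(y)\,d\|T\|(y).$$
Parallel transport is complex linear, so $T_t^0\ge0$. The two facts give, for $0<t\le1$ and some constant $A$,
$$T_t=T^0_t+O(tG_t+t),\qquad tG_t\le C,\qquad T_t\ge-A\omega. \tag{1}$$

The next lemma is essentially in [FS1]. We need a particular normalization.

**Lemma 1.** *A harmonic current can be written as*
$$T=\theta+i\partial\bar\partial u,\qquad \theta=\Omega+\partial S+\bar\partial\bar S .$$
*Here $\Omega$ is the Hodge-harmonic representative of $\{T\}$, $S$ is a $(0,1)$-form in $W^{1,2}$ with $\Lambda\partial S=0$, and $u\le-1$ is quasi-subharmonic with $\Delta u=2\Lambda T-2\Lambda\Omega$. With $\sigma=\bar\partial S\in L^2$ we have $\bar\partial T=-\partial\sigma$, so $dT$ is a continuous functional on $W^{1,2}$.*

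*Proof.* The $\partial\bar\partial$-lemma gives $T=\Omega+\partial S_0+\bar\partial\bar S_0$ for some current $S_0$ [FS1, §2]. Decompose
$$S_0=(\text{harmonic form})+\bar\partial v+S,\qquad S=\bar\partial^*\mathcal G\sigma,\quad \sigma=\bar\partial S_0=\bar\partial S,$$
where $\mathcal G$ is the Green operator. This gives the decomposition with $u=2\operatorname{Im}v$.

Since $\bar\partial^*S=0$, the Kähler identities give $\Lambda\partial S=0$. The formula for $\Delta u$ follows. As $\Lambda\Omega$ is a nonnegative constant, $u$ is quasi-subharmonic, and we subtract a constant to get $u\le-1$.

By (1) and Stokes' theorem,
$$0\le\int(T_t+A\omega)^2=\int(\Omega+A\omega)^2-2\int\sigma_t\wedge\bar\sigma_t .$$
The last integral is the squared $L^2$ norm of the $(0,2)$-form $\sigma_t$. Hence $\sigma\in L^2$, and $S\in W^{1,2}$ by elliptic regularity. ∎

For a difference $R$ of two harmonic currents, subtract their decompositions and put
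$$Q(R)=\int\theta\wedge\theta=\int\Omega\wedge\Omega-2\int\sigma\wedge\bar\sigma. \tag{2}$$

**Lemma 2.** *Fix $C_0\geq 0$. For $M\ge1$ and smooth $v\le-1$ with $\Delta v\ge-C_0$,*
$$\int_{\{v>-M\}}|\nabla v|^2=\int\min(|v|,M)\,\Delta v\le C_0M\operatorname{vol}(X). \tag{3}$$
*Put*
$$\rho=\mathbf 1_{\{v>-M\}}\big(M^{-2}|\nabla v|^2+M^{-1}(\Delta v+C_0)\big).$$
*Then $\int|S|^2\rho\to0$ as $M\to\infty$, uniformly in $v$ and uniformly for forms $S$ in a compact subset of $W^{1,2}$.*

*Proof.* The equality in (3) is integration by parts. For the inequality, replace $\Delta v$ by $\Delta v+C_0\ge0$. It follows that $\int\rho\le C/M$.

For real $\xi\in W^{1,2}$, integration by parts gives
$$\int\xi^2\Big(\frac{\Delta v}{|v|}+\frac{|\nabla v|^2}{v^2}\Big)=-2\int\frac{\xi\,\nabla\xi\cdot\nabla v}{|v|}\le\frac12\int\xi^2\frac{|\nabla v|^2}{v^2}+2\int|\nabla\xi|^2 .$$
We have $|v|\ge1$ everywhere, and $1/M\le1/|v|$ on $\{v>-M\}$. Taking $\xi=|S|$ therefore gives the Hardy inequality $\int|S|^2\rho\le C\|S\|_{W^{1,2}}^2$.

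Hence, for any smooth form $S^*$,
$$\int|S|^2\rho\le C\|S-S^*\|^2_{W^{1,2}}+C\|S^*\|_\infty^2/M .$$
A compact set can be approximated by finitely many smooth forms, which finishes the proof. ∎

**Cutoffs.** For $s\le0$ let $f_M(s)=\max(1+s/M,0)^3$. This function is $C^2$, vanishes for $s\le-M$, and satisfies
$$0\le f_M\le1,\qquad 0\le f_M'\le3/M,\qquad 0\le f_M''\le6/M^2 .$$

Let $v\le-1$ be quasi-subharmonic and let $K\subset\{v=-\infty\}$ be compact. By monotonicity of $v_t+Ct$ and compactness, there is $t_M\in(0,1]$ such that $f_M(v_t)$ vanishes on one fixed neighbourhood of $K$ for all $t\le t_M$. By (3) and the bound $v_t\ge v-C$, the functions $\chi_M=f_M(v_{t_M})$ satisfy
$$\chi_M=0\text{ near }K,\qquad \chi_M\to1\text{ in }W^{1,2}\text{ and pointwise on }\{v>-\infty\}. \tag{4}$$

From now on we normalize $\psi$ so that $\psi\le-1$ and $\omega+i\partial\bar\partial\psi\ge0$.

## 3. The singular contribution has a sign

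Let $T_1,T_2$ be harmonic currents that charge no polar set. Let $\Omega_j,S_j,u_j$ be their data from Lemma 1, and put
$$R=T_1-T_2,\qquad\varphi=u_1+u_2+\psi .$$
No lamination is involved in this section.

**Proposition 3.** $\displaystyle\limsup_{M\to\infty}\ \limsup_{t\to0}\int f_M(\varphi_t)\,R_t\wedge R_t\le Q(R)$.

*Proof.* In this proof every object is regularized by $P_t$, and we drop the index $t$. The number $Q(R)$ keeps its original meaning. Bounds $O(1)$ are uniform in $t\le1$ and $M\ge1$. We write $o(1)$ for a quantity with $\lim_{M\to\infty}\limsup_{t\to0}|\cdot|=0$.

Put $f=f_M(\varphi)$, $f'=f_M'(\varphi)$ and $f''=f_M''(\varphi)$. All three vanish outside $W=\{\varphi>-M\}$. Write
$$R=\theta+i\partial\bar\partial u,\qquad\theta=\Omega+\partial S+\bar\partial\bar S,$$
where $u=u_1-u_2$, $S=S_1-S_2$ and $\Omega=\Omega_1-\Omega_2$.

Apply (1) to $T_1$, $T_2$ and $\omega+i\partial\bar\partial\psi$. For a large constant $A$, the form
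$$B=T_1+T_2+i\partial\bar\partial\psi+A\omega=\Omega'+\partial S'+\bar\partial\bar S'+i\partial\bar\partial\varphi$$
satisfies $-B\le R\le B$. Here $S'=S_1+S_2$ and $\Omega'=\Omega_1+\Omega_2+A\omega$.

The Cauchy–Schwarz inequality for the positive forms $(B\pm R)/2$ gives, for $(1,0)$-forms $\alpha,\gamma$,
$$|\alpha\wedge\bar\gamma\wedge R|,\ \ |\alpha\wedge\bar\gamma\wedge B|\ \le\ (i\alpha\wedge\bar\alpha\wedge B)^{1/2}(i\gamma\wedge\bar\gamma\wedge B)^{1/2}. \tag{5}$$

We have $W\subset\{u_j>-M\}$ and $2\Lambda B=\Delta\varphi+2\Lambda\Omega'$. The forms $S,S'$ stay in a compact subset of $W^{1,2}$ as $t$ varies. So Lemma 2, applied to $u_1,u_2,\varphi$ with $C_0=2\Lambda\Omega'$, gives
$$\int_W(|S|^2+|S'|^2)\Big(\frac{|\nabla u|^2+|\nabla\varphi|^2}{M^2}+\frac{\Lambda B}{M}\Big)=o(1). \tag{6}$$

We also have
$$\frac1M\int_W|\nabla\varphi|^2=O(1),\qquad\frac1M\int_W|\nabla u|^2=o(1). \tag{7}$$
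The first estimate is (3). For the second, restore the index $t$ for a moment. Use (3), the bound $\Delta u_{j,t}\le2P_t\Lambda T_j$, the symmetry of $P_t$, and Jensen's inequality:
$$\frac1M\int_{\{u_{j,t}>-M\}}|\nabla u_{j,t}|^2\le2\int\min\Big(\frac{|u_{j,2t}|}M,1\Big)d\|T_j\|\le2\int\min\Big(\frac{|u_j|+C}M,1\Big)d\|T_j\| .$$
The right side tends to zero because $T_j$ does not charge $\{u_j=-\infty\}$. This proves (7).

Consider the nonnegative quantities
$$D_0=\int f'\,i\partial\varphi\wedge\bar\partial\varphi\wedge B,\qquad D_1=\int f''\,i\partial\varphi\wedge\bar\partial\varphi\wedge\Xi,\qquad D_2=\int f'\,\Xi\wedge B,$$
where $\Xi=i\partial u\wedge\bar\partial u$. Up to a constant factor, $D_1=\int f''|\partial\varphi\wedge\partial u|^2$.

**Step 1: $D_0=O(1)$.** Let $\tilde f$ be a primitive of $f_M$. Since $\partial\bar\partial B=0$, we have $\int i\partial\bar\partial\tilde f(\varphi)\wedge B=0$. That is,
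$$D_0+\int fB\wedge B=\int f\,\Omega'\wedge B+2\operatorname{Re}\int f\,\partial S'\wedge B .$$
The first term on the right is $O(1)$, since $B\ge0$ has fixed mass. By Stokes,
$$\int f\,\partial S'\wedge B=-\int f'\,\partial\varphi\wedge S'\wedge B+\int fS'\wedge\partial B .$$
By (5) and (6), the first integral on the right is $o(1)D_0^{1/2}$. Since $\partial B=-\bar\partial\partial\bar S'$, the second is bounded by $C\|\bar\partial(fS')\|_{L^2}\|\partial\bar S'\|_{L^2}$, which is $O(1)$ by (6). As $B\wedge B\ge0$, we obtain $D_0\le C+CD_0^{1/2}$.

**Step 2: $\int f\,\theta\wedge i\partial\bar\partial u=o(1)$.** By Stokes and (7),
$$\int f\,\Omega\wedge i\partial\bar\partial u=-\int f'\,i\partial\varphi\wedge\bar\partial u\wedge\Omega=o(1).$$
By Stokes again,
$$\int f\,\partial S\wedge i\partial\bar\partial u=-\int f'\,\partial\varphi\wedge S\wedge(R-\theta).$$
The part containing $R$ is $o(1)D_0^{1/2}=o(1)$, by (5) and (6). The part containing $\theta$ is bounded by $C\|\theta\|_{L^2}\big\|f'|\nabla\varphi||S|\big\|_{L^2}$, which is $o(1)$ by (6). The term with $\bar\partial\bar S$ is the complex conjugate.

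**Step 3: $\int f\,(i\partial\bar\partial u)^2\le o(1)$.** We have $i\partial\bar\partial\,\Xi=-(i\partial\bar\partial u)^2$. Therefore
$$\int f\,(i\partial\bar\partial u)^2=-\int i\partial\bar\partial f\wedge\Xi=-D_1-D_2+\int f'\,\Xi\wedge\Omega'+2\operatorname{Re}\int f'\,\Xi\wedge\partial S' .$$
The term with $\Omega'$ is $o(1)$ by (7). Since $\partial\Xi=-\partial u\wedge(R-\theta)$, Stokes gives
$$\int f'\,\Xi\wedge\partial S'=-\int f''\,\partial\varphi\wedge\Xi\wedge S'+\int f'\,\partial u\wedge R\wedge S'-\int f'\,\partial u\wedge\theta\wedge S' .$$
Up to constants, these three integrals are bounded respectively by
$$D_1^{1/2}\Big(\int f''|\nabla u|^2|S'|^2\Big)^{1/2},\qquad D_2^{1/2}\Big(\int f'|S'|^2\Lambda B\Big)^{1/2},\qquad\|\theta\|_{L^2}\Big(\int f'^2|\nabla u|^2|S'|^2\Big)^{1/2}.$$
Each factor in parentheses is $o(1)$ by (6). Completing the square,
$$\int f\,(i\partial\bar\partial u)^2\le-(D_1+D_2)+o(1)(D_1+D_2)^{1/2}+o(1)\le o(1).$$

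**Conclusion.** The regularized forms $\theta$ converge in $L^2$ as $t\to0$. Also $0\le1-f\le1$ and $\|1-f\|_{L^1}\le3\|\varphi\|_{L^1}/M=O(1/M)$. Hence $\int f\,\theta\wedge\theta=Q(R)+o(1)$. Expanding $R\wedge R=(\theta+i\partial\bar\partial u)^2$ and using Steps 2 and 3 proves the proposition. ∎

## 4. The truncated intersection vanishes

In a flow box, for $a\ne b$, the function $-\log|g_a-g_b|$ is positive and harmonic. The gradient estimate for such functions gives the well-known bound
$$|g_a'(z)-g_b'(z)|\le C\delta\log(1/\delta),\qquad\delta=|g_a(z)-g_b(z)|,\quad|z|\le3/4. \tag{8}$$
This is the only transverse estimate used in this section.

**Proposition 4.** *In the situation of §3, suppose that $T_1,T_2\in\mathcal H$. Then, for every $M$,*
$$\liminf_{t\to0}\int f_M(\varphi_t)\,|R_t\wedge R_t|=0 .$$

*Proof.* Put $T=T_1+T_2$ and $q=u_1+u_2$. Let $G_t$ and $T^0_t$ refer to $T$, and define
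$$N(x,r)=\int\frac{d\|T\|(y)}{d(x,y)^2+r^2}.$$

**Step 1: the cutoff controls $N$.** The scalar heat kernel $p_s$ is positive, and $p_s(x,y)\gtrsim s^{-2}$ when $d(x,y)^2\le s\le1$. Hence, for $t\le1/2$,
$$\int_t^1p_s(x,y)\,ds\gtrsim\frac1{d(x,y)^2+t}.$$
Moreover,
$$-q_t=-P_1q+\int_t^1\Delta q_s\,ds\ge2\int_t^1P_s\Lambda T\,ds-C .$$
Since $|q_t|\ge1$, it follows that
$$N(x,\sqrt t)\le C|q_t(x)|\le C|\varphi_t(x)|. \tag{9}$$

**Step 2: error terms.** By (9), $N(y,0)<\infty$ wherever $q(y)>-\infty$, hence for $\|T\|$-almost every $y$. At such points $tG_t(y)\to0$ by dominated convergence, because $tk_t\lesssim d^{-2}$. The triangle inequality gives
$$\int k_t(x,y)k_t(x,y')\,dV(x)\lesssim k_{4t}(y,y'). \tag{10}$$
As $tG_t$ is bounded, we deduce
$$t\int G_{2t}^2\,dV\lesssim\int tG_{8t}\,d\|T\|\longrightarrow0. \tag{11}$$

For positive $(1,1)$-forms $\beta_1,\beta_2$ we have $|(\beta_1-\beta_2)^2|\le(\beta_1+\beta_2)^2$. So (1) gives
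$$|R_t\wedge R_t|\le T_t^0\wedge T_t^0+O(tG_t^2+t).$$
By (11), it suffices to show that the following integral has lower limit zero:
$$\iiint f_M(\varphi_t(x))\,k_t(x,y)k_t(x,y')\,\big|\Pi_{xy}\tau(y)\wedge\Pi_{xy'}\tau(y')\big|\,dV(x)\,d\|T\|(y)\,d\|T\|(y'). \tag{12}$$

**Step 3: reduction to flow boxes.** Up to an exponentially small error, we may restrict (12) to $d(x,y),d(x,y')\le t^{1/4}$. Where the integrand is then nonzero, (9) gives
$$N(y,t^{1/4})\le CN(x,\sqrt t)\le M',$$
with $M'$ independent of $t$.

Since $\varphi_t\le\psi_t$, the cutoff vanishes on a fixed neighbourhood of $E$ for small $t$. Thus $y$ lies in a fixed compact subset of $Y$. Cover this set by finitely many compact sets $K\subset Y$, each in the part $\{|z|<1/2\}$ of a flow box.

For $y\in K$ and small $t$, write $y=(z,g_a(z))$ and $y'=(z',g_b(z'))$, with $|z'|<3/4$. Put $\delta=|g_a(z)-g_b(z)|$. Then $d(y,y')$ is comparable to $|z-z'|+\delta$. By Harnack's inequality, $d\|T\|(y')$ is comparable to $dA(z')\,d\mu(b)$ on $\{|z'|<3/4\}$, where $dA$ is area measure.

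The form $\tau(y)$ is a bounded multiple of $i\gamma\wedge\bar\gamma$, where $\gamma=dw-g_a'(z)dz$. In coordinates, $\Pi_{xy}=\mathrm{Id}+O(d(x,y))$. Using (8) and the bound on $g_b''$, we get
$$\big|\Pi_{xy}\tau(y)\wedge\Pi_{xy'}\tau(y')\big|\lesssim d(x,y)^2+d(x,y')^2+\delta^2\log^2\delta .$$

Since $d^2k_t\lesssim tk_{2t}$, the contribution of the first two terms tends to zero by (11). For the last term, integrate in $x$ using (10), and then in $z'$. For some $c>0$, its contribution is at most a constant times
$$J_K(t)=\int_K\mathbf 1_{\{N(y,t^{1/4})\le M'\}}\int\frac{\delta^2}{t}e^{-c\delta^2/t}\log^2\delta\ d\mu(b)\,d\|T\|(y).$$
The integrand is understood to be zero when $\delta=0$.

**Step 4: averaging over scales.** Put
$$r(y)=\inf\{r>0:N(y,r)\le M'\},\qquad L(y,b)=\log^+\frac1{\max(\delta,r(y))}.$$
Then $N(y,r(y))\le M'$ by monotone convergence. Also
$$L(y,b)\lesssim 1+\int_{|z'-z|<1/4}\frac{dA(z')}{|z-z'|^2+\delta^2+r(y)^2}.$$
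Therefore
$$\int L(y,b)\,d\mu(b)\lesssim1+N(y,r(y))\le1+M'. \tag{13}$$

Let $t\le1/e$ and $s=\delta^2/t$. Then $\log(1/\delta)\le(1+|\log s|)\log(1/t)$. Where the indicator in $J_K$ is nonzero we have $r(y)\le t^{1/4}$, so
$$\min\big(\log(1/\delta),\log(1/t)\big)\le4L(y,b).$$
Together these give
$$\log^2\delta\le4(1+|\log s|)^2\log(1/t)\,L(y,b).$$
By Tonelli's theorem and (13),
$$\int_0^{1/e}\frac{J_K(t)\,dt}{t\log(1/t)}\le4\int_0^\infty e^{-cs}(1+|\log s|)^2ds\ \int_K\int L\,d\mu\,d\|T\|<\infty .$$
The measure $dt/(t\log(1/t))$ has infinite mass near $0$. Hence $\liminf_{t\to0}\sum_KJ_K(t)=0$. ∎

**Corollary 5.** *If $T_1,T_2\in\mathcal H$ charge no polar set, then $Q(T_1-T_2)\ge0$. If they also have the same mass, then $T_1-T_2$ is closed.*

*Proof.* The inequality follows from Propositions 3 and 4. If the masses agree, then $\Lambda\Omega=0$, so $\Omega\wedge\Omega\le0$. Now (2) forces $\sigma=0$. Thus the real current $T_1-T_2$ is $\bar\partial$-closed, hence closed. ∎

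## 5. Proofs of Theorem A and Corollary B

For $T\in\mathcal H$, we have $dT=\int dh_a\wedge[\Gamma_a]\,d\mu(a)$ in flow boxes. So $dT$ has measure coefficients on $X\setminus E$. Since the plaques are disjoint, its total variation $|dT|$ is locally comparable to $|\nabla h_a|\,dA\,d\mu(a)$.

**Lemma 6.**

1. *A harmonic current on $X$ that is closed on $X\setminus E$ is closed.*
2. *For $T\in\mathcal H$, the measure $|dT|$ on $X\setminus E$ charges no polar set.*
3. *Let $T$ be a positive $\partial\bar\partial$-closed $(1,1)$-current on $X\setminus E$, of finite mass, charging no polar set. Then its extension by zero is harmonic on $X$.*

*Proof.* (1) Take $\chi_M$ as in (4), with $v=\psi$ and $K=E$. For a smooth test form $\alpha$, Lemma 1 gives
$$\langle dT,\alpha\rangle=\lim_M\langle dT,\chi_M\alpha\rangle=0 .$$

(2) Let $K\subset\{v=-\infty\}\setminus E$ be compact, and take $\chi_M$ as in (4). Let $O\Subset X\setminus E$ be a neighbourhood of $K$. Choose $\beta\in C_c^\infty(O)$ with $0\le\beta\le1$ and $\beta=1$ on $K$. Then
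$$\Big|\int_KdT\wedge\alpha\Big|\le|\langle dT,(1-\chi_M)\beta\alpha\rangle|+C\|\alpha\|_\infty|dT|(O\setminus K).$$
Let $M\to\infty$, using Lemma 1, and then shrink $O$ to $K$. This shows $|dT|(K)=0$. Inner regularity gives the claim.

(3) Take $\chi=\chi_M$ as in part (1). By estimate (1) and the convexity of $f_M$, we have $i\partial\bar\partial\chi\ge-(C/M)\omega$. Since $\int T\wedge i\partial\bar\partial\chi=0$, the measure $T\wedge i\partial\bar\partial\chi$ has total variation $O(1/M)$.

From $\int T\wedge i\partial\bar\partial(\chi^2)=0$ we then get $\int T\wedge i\partial\chi\wedge\bar\partial\chi=O(1/M)$. For $\xi\in C^\infty(X)$, expand the identity $\int T\wedge i\partial\bar\partial(\chi\xi)=0$ and apply Cauchy–Schwarz to the cross terms. This gives
$$\int\chi\,T\wedge i\partial\bar\partial\xi=O(M^{-1/2}).$$
Since $\chi_M\to1$ almost everywhere for $\|T\|$, the claim follows. ∎

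**Proof of Theorem A.** Let $\mathcal N$ be the cone of elements of $\mathcal H$ that charge no polar set. We first show that
$$\mathcal H=\mathcal N+\mathcal C. \tag{14}$$

Given $T\in\mathcal H$, define $T'$ in each flow box by keeping only the plaques on which $h_a$ is nonconstant. On such a plaque, $\nabla h_a$ has isolated zeros. So $T'$ is the part of $T|_{X\setminus E}$ that is absolutely continuous with respect to $|dT|$. In particular, it is well defined on $X\setminus E$.

By Lemma 6(2) and (3), $T'$ extends by zero to an element of $\mathcal N$. Then $T-T'$ lies in $\mathcal H$ and is closed off $E$. It is closed by Lemma 6(1). This proves (14).

Suppose that $\mathcal H\ne\mathcal C$. By (14), $\mathcal N$ contains a non-closed current $T_0$ of mass one. Then
$$\mathcal N\cap\mathcal C=\{0\},$$
since by Corollary 5 a closed element of $\mathcal N$ of mass one would differ from $T_0$ by a closed current.

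Let $T_1\in\mathcal N$ have mass one. By Corollary 5, $R=T_1-T_0$ is closed. In a flow box, express both currents using a common transverse measure $\mu$. Closedness then says that $R=\int c_a[\Gamma_a]\,d\mu(a)$ with real constants $c_a$. Put
$$R^\pm=\int\max(\pm c_a,0)\,[\Gamma_a]\,d\mu(a).$$
These currents correspond to the Jordan decomposition of $\|T_1\|-\|T_0\|$, so they are globally defined on $X\setminus E$. They are closed there, and $R^+\le T_1$, $R^-\le T_0$.

By Lemma 6(3) and (1), they extend to elements of $\mathcal N\cap\mathcal C$, so they vanish. Neither $T_0$ nor $T_1$ charges $E$, hence $T_1=T_0$. Thus $\mathcal N=\mathbb R_{\ge0}T_0$.

Finally, Corollary 5 applied to the pair $(T_0,0)$ gives $\{T_0\}^2\ge2\int\sigma\wedge\bar\sigma$. This is positive because $T_0$ is not closed. ∎

**Proof of Corollary B.** The singular set of $\mathcal F$ is finite, hence pluripolar. We use the following known facts, which need no hypothesis on the type of the singularities. They are all recalled in [DNS2, §1].

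* A nonzero harmonic current tangent to $\mathcal F$ exists [BS].
* Every harmonic current tangent to $\mathcal F$ has the flow box form of §1 [DNS1, Prop. 2.3].
* If $\mathcal C=\{0\}$, every leaf is hyperbolic.
* For a hyperbolic leaf, the mass of $\phi_*(\log^+(r/|\zeta|))$ tends to infinity (see also [Ch]). Hence every cluster value of the normalized currents is a directed harmonic current of mass one.

Theorem A gives uniqueness, so all these cluster values coincide. ∎

## 6. Closed currents

**Proof of Theorem C.** Write $Z=\Omega+i\partial\bar\partial u$, with $\Omega$ Hodge-harmonic. We claim that there is a constant $C_1$ such that, for every $\eta>0$, some continuous function $v$ on $Y$ satisfies
$$\Omega+i\partial\bar\partial v\le C_1\eta\,\omega\quad\text{on every plaque, in the sense of distributions.} \tag{15}$$

**Step 1: local regularizations.** Choose finitely many flow boxes $U_j$ and open sets $V_j\Subset U_j\cap\{|z|<1/2\}$. Choose smooth functions $\beta_j:X\to[0,1]$, equal to $1$ outside a compact subset of $V_j$. Do this so that the sets $\{\beta_j=0\}$ cover $Y$.

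In $U_j$ write $Z=\pi\int[\Gamma_b]\,d\mu_j(b)$, and put $\delta_b(z,w)=|w-g_b(z)|$. By the Poincaré–Lelong formula,
$$u=H_j+\int\log\delta_b\,d\mu_j(b),$$
where $H_j$ is smooth and $i\partial\bar\partial H_j=-\Omega$.

Let $m(r)$ be the supremum of $\mu_j\{b:\delta_b(x)\le r\}$ over all $j$ and all $x=(z,w)$ with $|z|\le3/4$. Each point lies on at most one plaque of a box, and $\mu_j$ has no atoms. By compactness, $m(r)\to0$ as $r\to0$.

Fix a smooth convex function $\lambda$ with $\lambda(s)=0$ for $s\le-1$ and $\lambda(s)=s$ for $s\ge1$. For $0<\varepsilon\le1$ define the continuous function
$$u_j(x,\varepsilon)=H_j(x)+\int\Big[\log\varepsilon+\lambda\Big(\log\frac{\delta_b(x)}\varepsilon\Big)\Big]d\mu_j(b).$$
It has three properties.

(a) It is nondecreasing in $\varepsilon$, because $\lambda'\le1$.

(b) On $\overline V_j$ we have $u_j(x,\varepsilon)\ge m(r)\log\varepsilon-C_r$ for each $r\in(0,1)$. Indeed, the integrand is at least $\max(\log\varepsilon,\log\delta_b)$.

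(c) For small $\varepsilon$, we have $|u_j-u_l|\le Cm(C\varepsilon)$ near $\overline V_j\cap\overline V_l$.

To prove (c), note that where $u>-\infty$,
$$u_j-u=\int\lambda_0\big(\log(\delta_b/\varepsilon)\big)\,d\mu_j(b),\qquad\lambda_0(s)=\lambda(s)-s .$$
The function $\lambda_0$ is $1$-Lipschitz and vanishes for $s\ge1$. So only plaques passing within $O(\varepsilon)$ of $x$ contribute. These plaques, with their transverse measures, correspond in the two boxes. In either box, $\delta_b(x)$ is comparable to the distance from $x$ to the plaque. Hence the two integrands differ by a bounded amount. This proves (c) on a dense set, and continuity gives it everywhere.

**Step 2: minimizing over the scale.** For small $c>0$ put
$$\Phi_j(x,\varepsilon)=u_j(x,\varepsilon)+\eta\beta_j(x)+\varepsilon-c\log\varepsilon,$$
and define, for $x\in Y$,
$$v(x)=\min\{\Phi_j(x,\varepsilon):\ j\text{ with }x\in\overline V_j,\ \ 0<\varepsilon\le1\}.$$

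By (b), $\Phi_j\to+\infty$ uniformly as $\varepsilon\to0$. So the minimum is attained and $v$ is lower semicontinuous.

By (a), a minimizing pair $(j,\varepsilon)$ has $\varepsilon\le c$. Compare it with $(l,\varepsilon)$, where $\beta_l(x)=0$. If $c$ is small in terms of $\eta$, then (c) gives $\beta_j(x)\le1/2$, so $x\in V_j$. Hence $v$ is also upper semicontinuous.

**Step 3: the Laplacian along a plaque.** Fix $x_0\in Y$ and a minimizing pair $(j,\varepsilon_0)$. Write $x_0=(z_0,g_a(z_0))$, and let
$$I=\{b:\ e^{-1}\le\delta_b(x_0)/\varepsilon_0\le e\}.$$
We let the scale vary holomorphically with $z$, following a neighbouring plaque. If $I$ is empty, put $\zeta(z)\equiv\varepsilon_0$. Otherwise choose $b_0\in I$ and put
$$\zeta(z)=\varepsilon_0\,\frac{(g_a-g_{b_0})(z)}{(g_a-g_{b_0})(z_0)} .$$
In both cases $\zeta$ is holomorphic and has no zeros. Let $q_b=(g_a-g_b)/\zeta$.

For $b\in I$, the quotient $(g_a-g_b)/(g_a-g_{b_0})$ has modulus at most $e^2$ at $z_0$. Because plaques are disjoint, it is either identically $1$ or omits both $0$ and $1$. Schottky's theorem and Cauchy's estimate therefore give
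$$|q_b'(z_0)|\le C\qquad(b\in I),$$
with an absolute constant $C$.

Near $z_0$, the smooth function $\Phi(z)=\Phi_j\big((z,g_a(z)),|\zeta(z)|\big)$ satisfies $\Phi\ge v$ on the plaque, with equality at $z_0$. Up to a harmonic function of $z$,
$$\Phi=H_j+\eta\beta_j+|\zeta|+\int\lambda(\log|q_b|)\,d\mu_j(b).$$
At $z_0$, the Laplacian of the last term is
$$\int_I\lambda''(\log|q_b|)\,|q_b'/q_b|^2\,d\mu_j(b)\le Cm(ec).$$
By (8), the Laplacian of $|\zeta|$ at $z_0$ is $\varepsilon_0|\zeta'/\zeta|^2\le Cc\log^2c$.

Choose $c$ so small that both bounds are at most $\eta$. Then $\Omega+i\partial\bar\partial\Phi\le C_1\eta\,\omega$ along the plaque at $x_0$, with $C_1$ independent of $x_0$ and $\eta$.

Locally on a plaque, let $p$ be a smooth solution of $i\partial\bar\partial p=\Omega-C_1\eta\,\omega$. We have shown that, at every point, $v+p$ is touched from above by a smooth function whose Laplacian is nonpositive at that point. So for $\epsilon>0$ and $h$ harmonic, $v+p-\epsilon|z|^2-h$ has no local minimum. Thus $v+p$ is superharmonic, which is (15).

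**Step 4: conclusion.** Let $T\in\mathcal H$. Take a smooth partition of unity $(\xi_j)$ near $Y$, subordinate to the flow boxes. Test (15) against $\xi_jh_a$ on each plaque and integrate transversally:
$$\int\xi_j\,T\wedge(\Omega-C_1\eta\,\omega)+\int v\ i\partial\bar\partial(\xi_jT)\le0 .$$
The currents $i\partial\bar\partial(\xi_jT)$ are measures on $Y$, and their sum is zero. Summing over $j$ and letting $\eta\to0$ gives $\int T\wedge\Omega\le0$.

For the reverse inequality, note that $\|Z\|(B(x,r))\lesssim r^2m(Cr)$ for small $r$. So for the current $Z$ we have $tG_t\to0$ uniformly. By (1), $Z_t\ge-\epsilon(t)\omega$ with $\epsilon(t)\to0$. Since $\int T\wedge\Omega=\int T\wedge Z_t$ for all $t$, this integral is nonnegative. Hence $\{Z\}\cdot\{T\}=0$.

Taking $T=Z$ gives $\{Z\}^2=0$. If $\mathcal H\ne\mathcal C$, then $\{Z\}$ is also orthogonal to the class $\{T_0\}$ of Theorem A, which has positive square. The Hodge index theorem gives $\{Z\}=0$, so $Z=0$. ∎

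**Proof of Corollary D.** A nonzero positive closed $(1,1)$-current on $\mathbb P^2$ has $\{Z\}^2>0$, so Theorem C gives the first statement.

An atom of an invariant transverse measure on a compact lamination lies on a compact leaf (see [Ka, §2]). So without compact leaves, $\mathcal C=\{0\}$. A nonzero directed harmonic current exists by Garnett's theorem (see [FS1, §2]), and Theorem A gives uniqueness. ∎
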